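# Prescribed virtual homological torsion in cubulated hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a cubulated hyperbolic group that is not virtually a free product of free and surface groups. We prove that every finite abelian group is a direct summand of the abelianization of a finite-index subgroup of $G$. This was known for closed hyperbolic 3-manifold groups (Sun) and for hyperbolic graphs of free groups with cyclic edge groups (Ascari–Fruchter). Instead of constructing surface subgroups, we show that infinite 2-cycles with finite coefficients can be closed up in finite covers.

## 1. Introduction

Say that a group $G$ has *all virtual torsion* if every finite abelian group is a direct summand of $H_1(G';\mathbb Z)$ for some finite-index $G'\le G$. Let $\mathcal E$ be the class of finite free products of finitely generated free groups and fundamental groups of closed hyperbolic surfaces, orientable or not.

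**Previous results.** Sun [Su] proved that closed hyperbolic 3-manifold groups have all virtual torsion. Chu and Groves [CG] extended this to irreducible 3-manifolds with empty or toroidal boundary and at least one hyperbolic piece. Ascari and Fruchter [AF1] proved it for hyperbolic graphs of virtually free groups with virtually cyclic edge groups that are not virtually in $\mathcal E$. For the same groups they later obtained exponential torsion growth along non-normal chains [AF2].

These proofs rest on a supply of immersed surfaces, due to Kahn–Markovic, Kahn–Wright, Calegari and Wilton. As far as I know, no such supply is available in a general cubulated hyperbolic group (see [Wil]), and even the existence of virtual torsion was not known in that generality.

**New results.** A group is *virtually special* if a finite-index subgroup is the fundamental group of a compact special cube complex. By Agol's theorem [Ag], this holds for every hyperbolic group acting properly and cocompactly on a CAT(0) cube complex.

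**Theorem A.** *A virtually special hyperbolic group has all virtual torsion if and only if it has no finite-index subgroup in $\mathcal E$.*

The groups in [AF1] and [Su] are virtually special [HsW, Ag], so Theorem A contains the main theorems of both papers. Its proof uses neither. It also applies to finitely presented $C'(1/6)$ groups [W1], one-relator groups with torsion and hyperbolic limit groups [W2], and hyperbolic free-by-cyclic groups [HaW]. It does not cover the non-hyperbolic groups in [CG].

The main tool is a closing theorem. A *splitting* of a hyperbolic group will mean a cocompact action on a tree, without inversions, with quasiconvex vertex and edge stabilizers. It is *malnormal* if stabilizers of distinct edges intersect trivially. Chains on a universal cover $\tilde X$ may have infinite support.

**Theorem B.** *Let $X$ be a compact special cube complex. Suppose that $G=\pi_1X$ is hyperbolic and one-ended, and has a malnormal splitting with vertex groups in $\mathcal E$. Let $M$ be a finite abelian group. For each $\lambda$ there is $K$ with the following property.*

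*Let $H\le G$ act cocompactly on a $\lambda$-quasiconvex subcomplex $Y\subset\tilde X$. Let $c$ be an $H$-invariant 2-chain with coefficients in $M$ such that $\partial c$ vanishes on the $K$-neighbourhood of $Y$. Then $c$ agrees on $Y$ with a 2-cycle invariant under a finite-index subgroup of $G$ containing $H$.*

We also obtain a profinite rigidity statement. Its residually free case answers, for hyperbolic surface factors, a question raised in [AF1, §6].

**Corollary C.** *Let $A\in\mathcal E$. Let $G$ be either a virtually special hyperbolic group or a finitely generated residually free group. If $\widehat G\cong\widehat A$, then $G\cong A$.*

**Outline.** Sections 3 and 4 prove Theorem B. Sections 5 and 6 glue finite covers of two crossing walls. Each crossing defines a class in $H^2$, and the gluing pattern forces certain combinations of these classes to be torsion. A 2-cycle from Theorem B shows that they generate a direct summand isomorphic to $M$. Section 7 reduces Theorem A to this situation.

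The idea of encoding torsion by linear equations along a branching locus comes from [Su, AF1]. Lemma 3.2 uses a counting argument in the spirit of Marshall Hall's theorem and Agol's gluing equations. Proposition 3.4 is a linear analogue of the Dehn filling steps in [Ag, W2].

## 2. Background

We write $N_r(Y)$ for the closed $r$-neighbourhood of $Y$. In cube complexes, distances are measured in the 1-skeleton and neighbourhoods are full subcomplexes. A set is *$H$-cofinite* if it is $H$-invariant with finitely many orbits. The limit set of $H$ is $\Lambda H$. We use the following known facts.

**(F1)** Hyperplanes of a special cube complex $X$ are embedded and two-sided. If $X$ is compact and $\pi_1X$ is hyperbolic, each quasiconvex subgroup is a retract of a finite-index subgroup [HW]. In a virtually special hyperbolic group, quasiconvex subgroups and products of two quasiconvex subgroups are separable [HW, Mi].

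**(F2)** In a cocompact hyperbolic CAT(0) cube complex, the convex hull of a $\lambda$-quasiconvex set lies within a distance of it depending only on $\lambda$ and the complex [Ha, Theorem H]. Thus a quasiconvex subgroup acts cocompactly on a convex subcomplex containing any given finite set.

**(F3)** In a group, the intersection of an $H$-cofinite set and an $A$-cofinite set is $(H\cap A)$-cofinite. If $H,A$ are quasiconvex in a hyperbolic group, so is $H\cap A$, and $H\cap gAg^{-1}$ is infinite for only finitely many double cosets $HgA$ [GMRS].

**(F4)** If $\Gamma$ is torsion-free, hyperbolic and virtually special, then $\widehat\Gamma$ is torsion-free. The closures of a malnormal family of quasiconvex subgroups form a malnormal family in $\widehat\Gamma$ [WZ, Proposition 3.2, Corollary 3.4].

**(F5)** The boundary of a one-ended hyperbolic group is connected, locally connected and without cut points [BM, Bo, Swa]. A torsion-free hyperbolic group with circle boundary is a closed surface group [CJ, Ga].

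**(F6)** If a hyperbolic group $G$ acts geometrically on $\tilde X$ and $A\le G$ is quasiconvex, then $A$ acts properly discontinuously and cocompactly on $\tilde X\cup(\partial G\setminus\Lambda A)$ (see [Swe]).

**(F7)** Groups in $\mathcal E$ are torsion-free, hyperbolic and virtually special. Their finitely generated subgroups are quasiconvex and lie in $\mathcal E$. A non-cyclic $C\in\mathcal E$ has $\chi(C)<0$ and $b_1(C)\ge1-\chi(C)$.

Until the end of Section 3, $\Gamma$ is a torsion-free virtually special hyperbolic group with a word metric.

**Lemma 2.1.**

1. *Given finitely many quasiconvex subgroups, there is a finite-index $\Gamma_0\lhd\Gamma$ such that $A\cap gAg^{-1}=1$ whenever $A$ is conjugate to one of them and $g\in\Gamma_0\setminus A$.*
2. *Let $H,A$ be quasiconvex with $H\cap gAg^{-1}=1$ for all $g\in\Gamma$, and let $\Delta\lhd\Gamma$ have finite index. Then some finite-index $\Gamma'\ge H$ satisfies $\Gamma'\cap gAg^{-1}\le\Delta$ for all $g\in\Gamma$.*

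*Proof.* (1) For each given $A$, use (F1) and (F3) to choose a finite-index overgroup of $A$ missing the double cosets $AgA\ne A$ with $A\cap gAg^{-1}\neq1$. Intersect the normal cores of these overgroups.

(2) Take $\Gamma_0$ from (1) for $H$ and $A$. For each $g\in\Gamma$, the pair $\{H\cap\Gamma_0,\ gAg^{-1}\cap\Gamma_0\}$ is a malnormal family in $\Gamma_0$. Since $\widehat\Gamma=\widehat\Gamma_0\Gamma$, (F4) shows that $\overline H\cap\gamma\overline A\gamma^{-1}$ is finite, hence trivial, for all $\gamma\in\widehat\Gamma$. The conjugates of elements of $\overline A\setminus\overline\Delta$ therefore form a compact set disjoint from $\overline H$. Some open subgroup containing $\overline H$ misses this set. Intersect it with $\Gamma$. ∎

## 3. Periodic points of linear systems

Let $V$ be a finite abelian group and $S$ a free $\Gamma$-set with finitely many orbits. Give $V^S$ the product topology and the action $(gz)(x)=z(g^{-1}x)$. A *linear system* over $\Gamma$ is a subgroup
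$$Z=\{z\in V^S:\ (g^{-1}z)|_\Phi\in Z_\Phi\text{ for all }g\in\Gamma\},$$
where $\Phi\subset S$ is finite and nonempty and $Z_\Phi\le V^\Phi$. We call the sets $g\Phi$ *windows* and the displayed conditions *rules*. Replacing $V$ by a power, we may take $S=\Gamma$, and we do so unless another $S$ is specified.

Two kinds of examples will be needed.

* Every finite invariant subgroup $E\le V^S$ is a linear system. Indeed, let $\langle g_1,\dots,g_j\rangle$ be a finite-index subgroup fixing $E$ pointwise, with fundamental domain $\Phi_0$. Take $\Phi=\Phi_0\cup\bigcup g_i\Phi_0$ and $Z_\Phi=E|_\Phi$.
* For $\Gamma=\mathbb Z$, every closed invariant subgroup is a linear system. Its annihilator is a finitely generated module because $\mathbb Z[t^{\pm1}]$ is Noetherian.

A point is *periodic* if its orbit is finite. Call $Z$ *approximable* if, for every quasiconvex $H\le\Gamma$, the periodic points of the fixed subgroup $Z^H$ are dense in $Z^H$. Equivalently, each point of $Z^H$ agrees on any given $H$-cofinite set with a periodic point of $Z^H$. Call $\Gamma$ *tame* if all its linear systems are approximable.

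A function $c$ is *$K$-admissible along $Y$* if $c|_{N_K(y)}\in Z|_{N_K(y)}$ for every $y\in Y$. Say that $Z$ has the *extension property* if for each $\lambda$ there is $K$ such that the following holds:

> If $Y\subset\Gamma$ is $\lambda$-quasiconvex, $c\in V^\Gamma$ is $K$-admissible along $Y$, and a subgroup $H$ preserves $Y$ and $c$, then $c$ agrees on $Y$ with a point of $Z^H$.

The goal of this section is the following.

**Theorem 3.1.** *Groups in $\mathcal E$ are tame. If $\Gamma$ has a malnormal splitting with vertex groups in $\mathcal E$, then every linear system over $\Gamma$ with the extension property is approximable.*

### 3.1 Closing up over a tree

Fix a splitting of $\Gamma$ with tree $T$. A *sheaf* $E$ consists of finite abelian groups $E_v,E_e$ for the vertices and edges, surjective homomorphisms $E_v\to E_e$ for $v\in e$, and a compatible $\Gamma$-action. A *section* over a subforest is a family $\sigma_v\in E_v$ whose images agree on each of its edges.

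**Lemma 3.2.** *Let $H$ be quasiconvex, and let $T_H$ be an $H$-cocompact subtree containing every vertex with nontrivial $H$-stabilizer. Every $H$-invariant section $\sigma$ over $T_H$ extends to an $H$-invariant periodic section over $T$.*

*Proof.* We first prove a special case.

$(*)$ *Let $\Delta\le\Gamma$ have finite index, and let $E$ be a $\Delta$-equivariant sheaf in which each $\Delta_v$ acts trivially on $E_v$. If $\sigma$ extends to a $\Delta$-invariant section over $\Delta T_H$, then $\sigma$ extends to an $(H\cap\Delta)$-invariant periodic section over $T$.*

Here $E$ descends to the finite graph $\Delta\backslash T$, and $\sigma$ descends to a section over a subgraph. Choose $N$ divisible by every $|E_v|$. Over each vertex $v$ of the quotient put $N$ vertices, using each element of $E_v$ as a label $N/|E_v|$ times. If $v$ is in the subgraph, distinguish one vertex labelled $\sigma_v$.

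At either end of an edge $e$, each element of $E_e$ is the image of the labels of exactly $N/|E_e|$ vertices. We can therefore match the vertices over the two ends so that the images of the labels agree. If $e$ is in the subgraph, we match the distinguished vertices to each other. This gives a finite covering graph whose labels form a section.

Lift $T\to\Delta\backslash T$ to a map $f$ into this cover, sending $T_H$ to the distinguished vertices. Pulling back the labels gives a section extending $\sigma$. It is periodic because there are only finitely many lifts. For $h\in H\cap\Delta$, the lifts $f$ and $f\circ h$ agree on $T_H$, hence everywhere. This proves $(*)$.

In general, let $v_1,\dots,v_k$ represent the $H$-orbits of vertices of $T_H$. The set
$$\{g\in\Gamma:\ gv_i=v_j,\ g\sigma_{v_i}\ne\sigma_{v_j}\}$$
is disjoint from $H$. It is a finite union of cosets of the quasiconvex subgroup $A_i\le\Gamma_{v_i}$ fixing $\sigma_{v_i}$. Since $HA_i$ is separable, some finite-index $\Gamma_1\ge H$ misses all these sets. Then $\sigma$ extends to a $\Gamma_1$-invariant section over $\Gamma_1T_H$.

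By separability, some finite-index normal subgroup $\Delta$ of $\Gamma$, contained in $\Gamma_1$, has each $\Delta_v$ acting trivially on $E_v$. So $(*)$ gives a periodic extension $\sigma'$ of $\sigma$. It need not be $H$-invariant, and we now repair this.

Choose a finite-index normal subgroup $\Gamma_2$ of $\Gamma$, contained in $\Gamma_1$ and fixing $\sigma'$. Put $\Gamma_3=H\Gamma_2$. The sections $h\sigma'$, $h\in H$, generate a $\Gamma_3$-equivariant subsheaf $E'$, whose restriction maps are again surjective. Each $(\Gamma_2)_v$ acts trivially on $E'_v$.

For $v\in T_H$ we have $E'_v=\langle\sigma_v\rangle$. Hence the whole group $(\Gamma_3)_v$ acts trivially on $E'_v$ for $v\in\Gamma_3T_H$. The other vertices form finitely many $\Gamma_3$-orbits and have trivial $H$-stabilizers. Lemma 2.1(2), applied in $\Gamma_3$, gives a finite-index subgroup $H\le\Gamma_4\le\Gamma_3$ with $(\Gamma_4)_v\le\Gamma_2$ for all these vertices. Now apply $(*)$ to $E'$ and $\Gamma_4$. ∎

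Let $Z\le V^\Gamma$ be a linear system with window $\Phi$, and fix a vertex $v_0$. Choose a finite subtree $T_0$ that meets every orbit of edges and contains $v_0$, $\Phi^{-1}v_0$, and $s^{\pm1}v_0$ for each generator $s$. Put
$$U_v=\{g:v\in gT_0\},\qquad W_e=\{g:e\subset gT_0\}.$$
These sets are cofinite under $\Gamma_v$ and $\Gamma_e$ respectively, so they are uniformly quasiconvex. Each window lies in some $U_v$. The vertices $v$ with $g\in U_v$ span the subtree $gT_0$. Consequently, functions on the sets $U_v$ that obey the rules and agree on the sets $W_e$ assemble to a point of $Z$.

Call $z\in Z$ *edge-finite* if $\{(gz)|_{W_e}:g\in\Gamma\}$ is finite for every edge $e$.

**Proposition 3.3.** *Suppose the vertex groups are tame and $H$ is quasiconvex. Every edge-finite $z\in Z^H$ is a limit of periodic points of $Z^H$.*

*Proof.* Let $E_e$ be the finite group generated by the functions $(gz)|_{W_e}$. Let $Z_v$ consist of the functions on $U_v$ that obey the rules for windows in $U_v$ and restrict into $E_e$ for every edge $e$ at $v$. This is a linear system over $\Gamma_v$. It contains every $(gz)|_{U_v}$, so it maps onto each such $E_e$.

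Fix $R$. By (F3) we can choose $T_H$ as in Lemma 3.2, containing $gT_0$ for all $g\in N_R(H)$. For $v\in T_H$, tameness gives a periodic $\sigma_v\in Z_v^{H_v}$ that agrees with $z$ on $U_v\cap N_R(H)$ and on $W_e$ for all edges $e$ of $T_H$ at $v$. Indeed, the union of these sets is $H_v$-cofinite. Choose the $\sigma_v$ $H$-equivariantly.

Periodic points are dense in $Z_v$, and there are finitely many orbits of edges. So we can choose finite subgroups $E_v\le Z_v$, $\Gamma$-equivariantly, that map onto the adjacent $E_e$ and contain $\sigma_v$ for $v\in T_H$. Lemma 3.2 extends $\sigma$ to an $H$-invariant periodic section. This assembles to a periodic point of $Z^H$ that agrees with $z$ on $N_R(H)$. ∎

### 3.2 Making a point edge-finite

A malnormal splitting has the following divergence property.

**(D)** *For all $\lambda,k$ there is $k'\ge k$ such that, if $Y$ is $\lambda$-quasiconvex and meets both $W_e$ and $W_f$ with $e\ne f$, then $N_k(W_e)\cap N_k(W_f)\subset N_{k'}(Y)$.*

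To see this, take $x$ in the intersection. A shortest path from $x$ to $Y$ stays within some distance $k''=k''(\lambda,k)$ of both $W_e$ and $W_f$, by quasiconvexity. The nonempty sets $N_{k''}(W_e)\cap N_{k''}(W_f)$ are finite by (F3) and fall into finitely many $\Gamma$-orbits. This bounds the length of the path.

**Proposition 3.4.** *Suppose the splitting is malnormal, the edge groups are tame, and $Z$ has the extension property. For quasiconvex $H$, the edge-finite points of $Z^H$ are dense in $Z^H$.*

*Proof.* Fix $z_0\in Z^H$ and $R$. Only finitely many $H$-orbits of sets $W_e$ meet any given neighbourhood of $H$. List representatives $e_1,e_2,\dots$ of the $H$-orbits of edges so that $t_i=\max\{R,d(H,W_{e_i})\}$ is nondecreasing. If the list is infinite, then $t_i\to\infty$. Put
$$A_i=N_{t_i}(H),\qquad Y_i=A_i\cup\bigcup_{j\le i}HW_{e_j}.$$
These sets are $\lambda$-quasiconvex with $\lambda$ independent of $i$. Take $K$ from the extension property, and take $K'$ from (D) with $k=K$. The set
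$$B_i=N_K(W_{e_i})\cap N_{K'}(A_i)$$
is nonempty and $H_{e_i}$-cofinite.

We claim that $\operatorname{diam}B_i$ is bounded by a constant $d_0$ once $t_i$ is large. Let $x,y\in B_i$. The midpoint of $[x,y]$ is within $K+O(1)$ of $W_{e_i}$, so its distance from $H$ is at least $t_i-K-O(1)$. By thinness of quadrilaterals, that distance is at most
$$\max\{0,\ t_i+K'-d(x,y)/2\}+O(1).$$
The $O(1)$ terms are independent of $i$, so the claim follows. Call these indices *large*; all but finitely many indices are large. For large $i$ we have $H_{e_i}=1$, since $B_i$ is finite and $\Gamma$ is torsion-free.

Let $Z_e$ be the group of functions on $N_K(W_e)$ that are $K$-admissible along $W_e$. It is a linear system over the tame group $\Gamma_e$. Choose finite sets $\mathcal P_e\subset Z_e$, $\Gamma$-equivariantly, such that each element of $Z_e$ agrees on any given subset of diameter at most $d_0$ with an element of $\mathcal P_e$. This is possible because periodic points are dense and there are finitely many $\Gamma_e$-orbits of such subsets.

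Suppose $z_{i-1}\in Z^H$ has been constructed. By tameness, choose a periodic $H_{e_i}$-invariant $p_i\in Z_{e_i}$ that agrees with $z_{i-1}$ on $B_i$. For large $i$, choose it in $\mathcal P_{e_i}$. Define $c$ to be $hp_i$ on $hN_K(W_{e_i})$ for $h\in H$, and $z_{i-1}$ elsewhere.

By (D), $c$ is well defined. It equals $z_{i-1}$ on $N_{K'}(A_i)$ and on $N_K(HW_{e_j})$ for $j<i$. Hence it is $K$-admissible along $Y_i$, and it is $H$-invariant. Let $z_i\in Z^H$ agree with $c$ on $Y_i$.

The $z_i$ converge, or the process stops, at a point $z\in Z^H$. This point equals $z_0$ on $N_R(H)$ and $p_i$ on $W_{e_i}$. Every $p_i$ is periodic, and all but finitely many lie in the sets $\mathcal P_{e_i}$. So $z$ is edge-finite. ∎

### 3.3 Free groups and surface groups

**Lemma 3.5.** *Let $A\le\Gamma$ be free and quasiconvex, let $U\subset\Gamma$ be $A$-cofinite, and let $Z'\le V^U$ be a linear system over $A$ containing $Z|_U$. For each $\lambda$ there is $K$ with the following property. If $Y\subset\Gamma$ is $\lambda$-quasiconvex, $c$ is $K$-admissible along $Y$, and $J\le A$ preserves both, then $c|_{Y\cap U}$ extends to a $J$-invariant point of $Z'$.*

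*Proof.* Assume $Y\cap U\neq\emptyset$. Identify $U$ with the product of $A$ and a finite set. For a vertex $y$ of a Cayley tree of $A$, let $B(y)\subset U$ be the set of points over the $r$-ball about $y$. Choose $r$ so that every window of $Z'$ lies in some $B(y)$.

Let $Y'$ be the subtree spanned by the projection of $Y\cap U$. Geodesics of the tree are uniform quasigeodesics of $\Gamma$. So, for $K$ large in terms of $\lambda$, each $B(y)$ with $y\in Y'$ lies in a $K$-ball centred in $Y$. Hence $c|_{B(y)}\in Z'|_{B(y)}$.

Now work outwards from $Y'$. Given an element of $Z'|_{B(y)}$ and a next vertex $y'$, choose an element of $Z'|_{B(y')}$ that agrees with it on the overlap. Since $J$ acts freely on the tree, the choices can be made equivariantly. They assemble to a point of $Z'$, because $\{y:x\in B(y)\}$ is a subtree for each $x\in U$. ∎

**Lemma 3.6.** *If $\Gamma$ has a malnormal splitting with free vertex groups and infinite cyclic edge groups, then every linear system $Z$ over $\Gamma$ has the extension property.*

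*Proof.* Let $Y\ne\emptyset$, $c$ and $H$ be as in the definition. Replace $Y$ by a neighbourhood of radius depending only on $\lambda$, so that $Y$ is connected in the Cayley graph and contains $W_e$ whenever $H_e\ne1$. The latter is possible because both limit points of such a $W_e$ are limit points of $Y$.

Then $T_Y=\bigcup_{y\in Y}yT_0$ is an $H$-invariant subtree. Its edges are those for which $W_e$ meets $Y$, and $H$ acts freely on the other edges. The set $Y^*=Y\cup\bigcup_{e\subset T_Y}W_e$ is quasiconvex, with constant depending only on $\lambda$.

Let $Z_v$ consist of the functions on $U_v$ that obey the rules and restrict into $Z|_{W_e}$ for every edge $e$ at $v$. Since $\Gamma_e\cong\mathbb Z$, each $Z|_{W_e}$ is a linear system, and hence so is $Z_v$. Let $k$ be a constant from Lemma 3.5 that works for $Y^*$ and all the $Z_v$. Take $k'$ from (D) for $Y$ and $k$.

Suppose $c$ is $K$-admissible along $Y$, with $K$ large in terms of $\lambda,k,k'$. For $e\subset T_Y$, apply Lemma 3.5 to the system $Z|_{N_k(W_e)}$ over $\Gamma_e$ and the set $N_{k'}(Y)$. We get an $H_e$-invariant $p_e\in Z|_{N_k(W_e)}$ that agrees with $c$ on $N_k(W_e)\cap N_{k'}(Y)$. Choose these $H$-equivariantly.

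Let $c'$ equal $p_e$ on $N_k(W_e)$ for $e\subset T_Y$, and $c$ elsewhere. By (D), $c'$ is well defined. It equals $c$ on $Y$ and is $k$-admissible along $Y^*$.

For $v\in T_Y$, Lemma 3.5 now gives $\sigma_v\in Z_v$, chosen $H$-equivariantly, that agrees with $c'$ on $Y^*\cap U_v$. These functions agree across the edges of $T_Y$. Extend the family outwards over $T$, using surjectivity of $Z_v\to Z|_{W_e}$. This can be done equivariantly because $H$ acts freely outside $T_Y$. The family assembles to the required point of $Z^H$. ∎

*Proof of Theorem 3.1.* If the edge groups are trivial, every point is edge-finite. By Proposition 3.3, free groups are therefore tame, as are free products of tame groups.

Cutting a closed hyperbolic surface along a two-sided simple closed geodesic gives a splitting as in Lemma 3.6. So surface groups are tame by Propositions 3.3 and 3.4. Thus all groups in $\mathcal E$ are tame. The second assertion follows from the same two propositions and (F7). ∎

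## 4. Proof of Theorem B

Let $X$ be a compact special cube complex with $G=\pi_1X$ hyperbolic and one-ended. Let $\kappa$ be a hyperbolicity constant for the 1-skeleton of $\tilde X$, valid both for slim triangles and for the Gromov product inequality. In this section $O(1)$ depends only on $X$. Fix $n\ge 1$ with $nM=0$.

We push 1-cycles to infinity using local connectivity of $\partial G$, as in the semistability arguments going back to [BM].

**Lemma 4.1.** *Let $e$ be an edge from $x$ to $y$. Let $\rho_x,\rho_y$ be geodesic rays from $x,y$ that end in a compact connected set $\Lambda\subset\partial G$. There is a 2-chain $\tau_e$ over $\mathbb Z/n$ with*
$$\partial\tau_e=e+\rho_y-\rho_x,$$
*supported within $O(1)$ of the union of the geodesic rays from $x$ to $\Lambda$.*

*Proof.* Take the convex hull of those rays together with $e$ and $\rho_y$. By (F2) it lies in the stated neighbourhood. It is simply connected and hyperbolic with boundary $\Lambda$, so it has one end.

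For each $R$, join $\rho_x$ to $\rho_y$ by a path in the hull that avoids $N_R(x)$, and fill the resulting loop in the hull. The boundary of this filling agrees with $e+\rho_y-\rho_x$ on $N_{R-1}(x)$. The coefficients are finite, so a subsequence of these fillings converges as $R\to\infty$. ∎

Suppose we choose a ray for each vertex, and a chain $\tau_e$ for each edge, in the support of a 1-cycle $w$ with coefficients in $M$. If these families are locally finite, the rays cancel and
$$\partial\sum_e w(e)\tau_e=w.\tag{4.1}$$

**Proposition 4.2.** *For each $\lambda$ there is $K$ with the following property. Suppose a subgroup $H\le G$ preserves a $\lambda$-quasiconvex subcomplex $Y$ and a 2-chain $c$ over $M$, and that $\partial c=0$ on $N_K(Y)$. Then $c$ agrees on $Y$ with an $H$-invariant 2-cycle.*

*Proof.* By (F2) we may assume that $Y$ is convex. Let $\pi$ be the gate projection to $Y$, so that $d(x,y)=d(x,\pi x)+d(\pi x,y)$ for all vertices $y\in Y$.

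Let $c_0$ be the restriction of $c$ to the squares having a vertex in $N_{K-2}(Y)$, and put $w=\partial c_0$. Every vertex $x$ in the support of $w$ has $K-1\le d(x,Y)\le K$.

By cocompactness, a bi-infinite geodesic passes within $O(1)$ of $x$. One of its endpoints $\xi_x$ satisfies $(\xi_x|x)_{\pi x}\ge K-O(1)$. Choose these points, and rays $\rho_x$ from $x$ to $\xi_x$, $H$-equivariantly.

Let $e=xy$ be in the support of $w$, and put $p=\pi x$. Then $(\xi_x|\xi_y)_p\ge K-O(1)$. By local connectivity, $\xi_x$ and $\xi_y$ lie in a compact connected set $\Lambda_e$ on which $(\,\cdot\,|x)_p\ge k(K)$, where $k(K)\to\infty$ as $K\to\infty$. The bound is uniform in $p$ by cocompactness.

Choose $\tau_e$ by Lemma 4.1, $H$-equivariantly. For $K$ large, every vertex $v$ of $\rho_x$, of $\rho_y$, or of the support of $\tau_e$ satisfies $(v|x)_p>\kappa$.

The gate identity gives $(x|\pi v)_p=0$ and $(v|\pi v)_p=d(p,\pi v)$. The first equality shows that $v\notin Y$. Together with hyperbolicity, the two equalities show that $d(p,\pi v)\le\kappa$. So $x\in N_{K+\kappa}(\pi v)$, and each $v$ occurs for only finitely many $e$.

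By (4.1), the chain $c_0-\sum_ew(e)\tau_e$ is the required cycle. ∎

*Proof of Theorem B.* The 2-cycles over $M$ form a linear system on the free $G$-set of squares of $\tilde X$. Through the quasi-isometry between $G$ and $\tilde X$, Proposition 4.2 gives this system the extension property. By Theorem 3.1 it is approximable.

Extend $c|_Y$ to an $H$-invariant cycle by Proposition 4.2. Since $H$ is quasiconvex and $Y/H$ is compact, this cycle agrees on $Y$ with an $H$-invariant periodic cycle. ∎

## 5. Two crossing walls

In Sections 5 and 6 we assume:

**(H)** $X$ and $G$ satisfy the hypotheses of Theorem B, $G$ is not a surface group, and all hyperplane stabilizers lie in $\mathcal E$.

Any two distinct points of $\partial G$ lie on opposite sides of some hyperplane whose limit set contains neither. Indeed, a geodesic joining them crosses infinitely many hyperplanes, each once. By uniform quasiconvexity and uniform local finiteness, only finitely many hyperplanes have a given limit point. The limit set of such a hyperplane separates the two points in $\partial G$.

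**Lemma 5.1.** *There is a non-cyclic quasiconvex subgroup $C\in\mathcal E$ of $G$ such that $\partial G\setminus\Lambda C$ has two distinct $C$-invariant components $\Omega^+$ and $\Omega^-$.*

*Proof.* First let $A\in\mathcal E$ be any quasiconvex subgroup, $\Omega$ a component of $\partial G\setminus\Lambda A$, and $A_\Omega$ its stabilizer in $A$. Components are open by (F5). So by (F6), $A_\Omega$ acts properly and cocompactly on the connected, locally compact space $\Omega$. It is therefore finitely generated, and hence quasiconvex and in $\mathcal E$ by (F7).

The $A_\Omega$-translates of a compact subset of $\Omega$ accumulate only on $\Lambda A_\Omega$. Hence the frontier of $\Omega$ lies in $\Lambda A_\Omega$, and $\Omega$ is also a component of $\partial G\setminus\Lambda A_\Omega$.

By (F5), $\partial G$ is a locally connected continuum without cut points, and it is not a circle. It therefore contains a theta graph [Ku, §52]: two points $\xi^\pm$ joined by three arcs with disjoint interiors.

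Choose a hyperplane whose limit set separates $\xi^+$ from $\xi^-$, and let $A$ be its stabilizer. Let $\Omega$ be the component of $\partial G\setminus\Lambda A$ containing $\xi^+$. Let $\Omega^-$ be the component of $\partial G\setminus\Lambda A_\Omega$ containing $\xi^-$, and let $C$ be its stabilizer in $A_\Omega$.

By the first part, applied twice, $\Omega^-$ is a component of $\partial G\setminus\Lambda C$ and is disjoint from $\Omega$. The component $\Omega^+$ containing $\Omega$ is $C$-invariant and distinct from $\Omega^-$. Finally, $\Lambda C$ meets the interiors of all three arcs, so $C$ is not cyclic. ∎

**The first wall.** Apply Urysohn's lemma to the compact quotient in (F6). We get a continuous $C$-invariant function $\phi$ on $\tilde X\cup(\partial G\setminus\Lambda C)$ that equals $1$ on $\Omega^+$ and $0$ on the other components. Let $a$ be the indicator function of the vertices where $\phi>1/2$.

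The coboundary $\delta a$ is supported on finitely many $C$-orbits of edges. By (F2), choose a convex $C$-cocompact subcomplex $P$ containing these edges and all squares that contain one of them.

**The second wall.** Choose $1\neq g\in C$ and a hyperplane $\mathfrak q$ separating the two fixed points of $g$ as above. Let $Q$ be its carrier, $D$ its stabilizer, and $b$ the indicator function of the vertices on one side. Put
$$I=P\cap Q,\qquad J=C\cap D.$$
Then $I$ is nonempty, convex and $J$-cocompact. Counting signed crossings with the $C$-translates of $\mathfrak q$ defines a homomorphism $\beta:C\to\mathbb Z$.

**Lemma 5.2.** *After replacing $C$ by a finite-index subgroup, and $J$ accordingly, $\beta$ is onto. The same then holds for the homomorphism defined in this way for any finite-index subgroup of $C$ containing $J$.*

*Proof.* The $C$-translates of $\mathfrak q$ are disjoint, and $C$ acts on the dual tree with one orbit of edges. For large $j$, the hyperplanes $g^{\pm j}\mathfrak q$ lie on opposite sides of $\mathfrak q$. So every vertex of this tree has valence at least two.

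By separability of $J$, this remains true in the quotient by a suitable finite-index $C_0\lhd C$. The finite quotient graph thus contains an embedded circuit. Since $C$ is transitive on its edges, some such circuit passes through the image of $\mathfrak q$. So the crossing homomorphism of $C_0$ is onto.

Replace $C$ by $C_0$, and let $J\le C_1\le C$ have finite index. The image of $\mathfrak q\cap P$ in $P/C_1$ maps homeomorphically to its image in $P/C$. Hence the full preimage of a loop with $\beta=1$ has intersection number one with it. ∎

Make this replacement. From now on $J,P,Q,I,a,b$ are fixed.

Orient the edges of $X$ so that opposite sides of each square are parallel. We use the standard cubical cup product. On a square with boundary $e_1+e_2'-e_1'-e_2$, where $e_i'$ is opposite $e_i$, it is
$$(\eta\cup\zeta)(\square)=\eta(e_1)\zeta(e_2')-\eta(e_2)\zeta(e_1').$$
For a 0-cochain $\epsilon$ and an edge $e$ from $x$ to $y$, set $(\epsilon\cup\eta)(e)=\epsilon(x)\eta(e)$ and $(\eta\cup\epsilon)(e)=\eta(e)\epsilon(y)$. If $\eta$ is a 1-cocycle, then
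$$\delta(\epsilon\cup\eta)=\delta\epsilon\cup\eta,\qquad\delta(\eta\cup\epsilon)=-\eta\cup\delta\epsilon.\tag{5.1}$$

The integral cocycle $\theta=\delta a\cup\delta b$ is $J$-invariant and supported in $I$. For $J$-invariant chains and cochains, $\langle\cdot,\cdot\rangle_J$ denotes their pairing on $\tilde X/J$.

**Lemma 5.3.** *There is a $C$-equivariant homomorphism $\Sigma$ from 1-cycles on $P$ to 2-cycles on $\tilde X$, both over $M$, with the following properties.*

1. *For each $r$ there is $r'$ such that $\Sigma f$ on $N_r(I)$ depends only on $f$ on $P\cap N_{r'}(I)$.*
2. *If $f$ is $J$-invariant, then $\langle\theta,\Sigma f\rangle_J=\langle\delta b,f\rangle_J$.*

*Proof.* For each sign, choose rays $\rho_x^\pm$ from the vertices of $P$ to $\Omega^\pm$, $C$-equivariantly. Any two points of $\Omega^\pm$ lie in a compact connected subset of $\Omega^\pm$. So Lemma 4.1 gives chains $\tau_e^\pm$ for the edges of $P$, which we also choose equivariantly.

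There are finitely many orbits of these rays and chains, and each has compact closure in $\tilde X\cup\Omega^\pm$. By (F6) the families are locally finite. Put
$$\Sigma^\pm f=\sum_ef(e)\tau_e^\pm,\qquad\Sigma=\Sigma^--\Sigma^+.$$
By (4.1), $\partial\Sigma^\pm f=f$, so $\Sigma f$ is a cycle. Statement (1) follows from local finiteness and compactness of $N_r(P)/C$.

We have $a=0$ at all but finitely many vertices of the support of $\tau_e^-$. Thus, on the support of $\Sigma^-f$, the cochain $a\cup\delta b$ vanishes outside $Q\cap N_R(P)$ for some $R$. This set is $J$-cocompact, so Stokes' formula applies on $\tilde X/J$. Since $\theta=\delta(a\cup\delta b)$, it gives
$$\langle\theta,\Sigma^-f\rangle_J=\langle a\cup\delta b,f\rangle_J.$$
In the same way, $\langle\theta,\Sigma^+f\rangle_J=\langle(a-1)\cup\delta b,f\rangle_J$. Subtracting proves (2). ∎

## 6. Constructing the torsion

**Proposition 6.1.** *Under (H), the group $G$ has all virtual torsion.*

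*Proof.* Write $M=\bigoplus_{i=1}^k\langle\mu_i\rangle$, where $k\ge1$ and $\mu_i$ has order $n_i\ge2$. Let $n=n_0$ be the least common multiple of $n_1,\dots,n_k$. Put $s_i=n/n_i$ for $0\le i\le k$.

Let $K$ be the constant of Theorem B for $\lambda=3\kappa+1$. Put $r=2K+4$ and take $r'$ from Lemma 5.3. Choose $L>8\kappa$ with $L/3-2\kappa>r$.

**Step 1: height functions.** Only finitely many double cosets $JgJ$ satisfy $d(I,gI)<L$. By separability of $J$, we may replace $C$ and $D$ by finite-index subgroups containing $J$ so that
$$d(I,gI)\ge L\qquad\text{for all }g\in(C\cup D)\setminus J.\tag{6.1}$$

The restriction of $\delta b$ to $P$ is supported in $I$. Since $P$ is simply connected and $I$ is connected, there is an integer-valued function $F_P$ on the vertices of $P$ with
$$\delta F_P=\sum_{g\in C/J}g\,\delta b,\qquad F_P|_I=b.$$
It is 1-Lipschitz, and it is constant along edges outside the translates of $I$. Also $F_P(gx)=F_P(x)+\beta(g)$, so $\beta(J)=0$.

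By Lemma 5.2, $\beta$ is onto, so $J$ has infinite index in $C$. We may therefore take the subgroup $C\ge J$ above to have arbitrarily large index. By (F7) we can make $b_1(C)\ge b_1(J)+2$. Then there is a homomorphism $\psi:C\to\mathbb Z$ vanishing on $J$ such that $(\beta,\psi):C\to\mathbb Z^2$ is onto. Choose $t,u\in C$ mapping to $(1,0)$ and $(0,1)$.

**Step 2: a cover of the first wall and a 1-cycle on it.** Choose a vertex $o\in I$ with $b(o)=0$, and a path $\omega$ in $P$ from $o$ to $uo$. Choose $q>0$ so that $|F_P|>r'+1$ on both paths $t^{\pm q}\omega$. Let $\gamma$ be a path in $P$ from $t^{-q}o$ to $t^qo$. Choose an integer $\ell$ so that
$$|F_P|<\ell-r'-1\quad\text{on }\gamma\cup t^q\omega\cup t^{-q}\omega.$$
Put $m=(k+1)\ell$, and define
$$C'=\{g\in C:\ \beta(g)\equiv0\ (\mathrm{mod}\ m),\ \ \psi(g)\equiv0\ (\mathrm{mod}\ n)\},\qquad\bar P=P/C'.$$
The deck group of $\bar P\to P/C$ is $\mathbb Z/m\times\mathbb Z/n$, generated by $t$ and $u$. The function $F_P$ descends to $\bar P$ modulo $m$, and $\bar I=I/J$ embeds in $\bar P$. Define the *junctions*
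$$I_{ij}=t^{i\ell}u^j\bar I\qquad(0\le i\le k,\ j\in\mathbb Z/n).$$
Let $b_{ij}$ be the copy of $\delta b$ supported in $I_{ij}$, regarded as a 1-cocycle on $\bar P$. For $1\le i\le k$, let $\epsilon_i$ be the indicator function of $F_P\in\{1,\dots,i\ell\}$ modulo $m$. Then
$$\delta\epsilon_i=\sum_jb_{0j}-\sum_jb_{ij}.\tag{6.2}$$

Using bars for images in $\bar P$, put $f_0=0$ and
$$f_i=\mu_i\sum_{j=0}^{n_i-1}t^{i\ell}u^{js_i}\bar\gamma\qquad(1\le i\le k).$$
The boundary of $f_i$ has one part in each of the two connected graphs $\bigcup_jt^{i\ell\pm q}u^j\bar\omega$. The coefficients of each part sum to $\pm n_i\mu_i=0$. By adding chains in these graphs to $\sum_if_i$, we obtain a 1-cycle $f$ on $\bar P$.

On the $r'$-neighbourhood of $\bigcup_jI_{ij}$, the function $F_P$ is within $r'+1$ of $i\ell$ modulo $m$. By the choice of $q$ and $\ell$, we have $f=f_i$ there. In particular $f$ is $u^{s_i}$-invariant there.

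Along $\gamma$, the function $F_P$ goes from $-q$ to $q$ while staying in $(-\ell,\ell)$. Therefore $\sum_j\langle b_{0j},\bar\gamma\rangle=1$. It follows that
$$\langle b_{00},f\rangle=0,\qquad\sum_{j=0}^{s_i-1}\langle b_{ij},f\rangle=\mu_i\quad(1\le i\le k).\tag{6.3}$$

Let $f_{ij}$ be the pullback of $f$ under $P\to\bar P\xrightarrow{t^{i\ell}u^j}\bar P$. Put $z_{ij}=\Sigma f_{ij}$, a $C'$-invariant 2-cycle. By Lemma 5.3,
$$z_{ij}=z_{i,j+s_i}\ \text{ on }N_r(I),\qquad\langle\theta,z_{ij}\rangle_J=\langle b_{ij},f\rangle.\tag{6.4}$$

**Step 3: covers of the second wall.** For each $i$, divide the junctions $I_{ij}$ into classes according to $j$ modulo $s_i$. Call these classes *necklaces of level $i$*. Each has $n_i$ members, and there is a single necklace of level $0$.

For each necklace $\nu$, Theorem B and (6.4) give a $J$-invariant periodic 2-cycle $p_\nu$ that agrees on $N_r(I)$ with $z_{ij}$ for every $I_{ij}\in\nu$. Replace $D$ by a finite-index subgroup that contains $J$ and fixes every $p_\nu$.

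As in Step 1, there is a function $F_Q$ on the vertices of $Q$, and a homomorphism $\alpha:D\to\mathbb Z$ vanishing on $J$, with
$$\delta F_Q=\sum_{g\in D/J}g\,\delta a,\qquad F_Q|_I=a,\qquad F_Q(gx)=F_Q(x)+\alpha(g).$$
For a necklace $\nu$ of level $i$, let
$$\bar Q_\nu=(Q\times\mathbb Z/n_i)/D,\qquad g(x,h)=(gx,h-\alpha(g)).$$
This is a finite cover of $Q/D$; we do not need it to be connected. The sets $I\times\{h\}$ give $n_i$ disjoint copies of $\bar I$ in it.

The function $F_\nu(x,h)=F_Q(x)+h$ is well defined on $\bar Q_\nu$ modulo $n_i$. It equals $h+a$ on the $h$-th copy of $\bar I$, and it is constant along edges outside the copies. Let $a_{\nu,h}$ be the cocycle $\delta a$ supported in the $h$-th copy. Then
$$\delta\mathbf 1_{\{F_\nu=h+1\}}=a_{\nu,h}-a_{\nu,h+1}.\tag{6.5}$$

For each $\nu$, glue these $n_i$ copies of $\bar I$ to the $n_i$ junctions of $\nu$, in any order, by the identity of $\bar I$. We obtain a compact connected complex
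$$\mathcal Y=\bar P\cup\bigcup_\nu\bar Q_\nu$$
with a natural map to $X$. Let $H$ be the image of $\pi_1\mathcal Y$ in $G$.

**Step 4: closing up.** The universal cover of $\mathcal Y$ is a tree of *pieces*, which are copies of $P$ and $Q$. Under a lift $\tilde{\mathcal Y}\to\tilde X$, each piece maps isomorphically to a translate of $P$ or $Q$. Adjacent pieces map to $gP$ and $gQ$ for a common $g$, and so their images meet in $gI$. We now use the standard broken-geodesic argument (compare [Gi]).

Let $Y_0,\dots,Y_s$ be the images of the pieces along a geodesic in the tree. Take vertices $x_0\in Y_0$ and $x_{s+1}\in Y_s$. For $1\le j\le s$, let $x_j$ be the gate of $x_{j-1}$ in $Y_j$. It lies in $Y_{j-1}\cap Y_j$.

Join consecutive $x_j$ by geodesics. By the gate identity, any two consecutive segments form a geodesic. By (6.1), all segments other than the first and last have length at least $L$. So the path is an $L$-local geodesic. By [BH, III.H.1.13], it is a $(3,2\kappa)$-quasigeodesic, and every geodesic with the same endpoints lies within $3\kappa$ of it.

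Hence the image $Y$ of $\tilde{\mathcal Y}$ is $\lambda$-quasiconvex, and the images of distinct non-adjacent pieces are more than $r$ apart. We identify pieces with their images. The group $H$ acts cocompactly on $Y$.

Assign a 2-cycle on $\tilde X$ to each piece as follows.

* A piece over $\bar P$ is $gP$, where $P\xrightarrow{g}gP\to\bar P$ is the quotient map. This determines the coset $gC'$. Assign the cycle $gz_{00}$.
* A piece over $\bar Q_\nu$ is $gQ$, where $Q\xrightarrow{g}gQ\to\bar Q_\nu\to Q/D$ is the quotient map. This determines the coset $gD$. Assign the cycle $gp_\nu$.

The assignment is well defined and $H$-equivariant. Two pieces meeting over $I_{ij}\in\nu$ can be written as $gP$ and $gQ$ with assigned cycles $gz_{ij}$ and $gp_\nu$. These cycles agree on $N_r(gI)$.

We have $d(x,I)\le d(x,P)+d(x,Q)$, because a hyperplane separating $x$ from $P\cap Q$ separates it from $P$ or from $Q$. Thus $N_{K+2}(gP)\cap N_{K+2}(gQ)\subset N_r(gI)$.

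So there is a well-defined $H$-invariant chain $c$ that equals the assigned cycle on the $(K+2)$-neighbourhood of each piece and is zero elsewhere. Its boundary vanishes on $N_K(Y)$.

Theorem B gives a finite-index subgroup $G'\ge H$ and a $G'$-invariant cycle equal to $c$ on $Y$. Let $z$ be the induced 2-cycle on $X'=\tilde X/G'$. The map $\tilde{\mathcal Y}\to\tilde X$ descends to $\mathcal Y\to X'$.

**Step 5: the direct summand.** A finitely supported cochain can be pushed forward along a covering map by summing over fibres. This operation commutes with $\delta$.

The map $\bar I\cong I_{ij}\to X'$ extends to a covering $\tilde X/J\to X'$. Let $x_{ij}\in H^2(X';\mathbb Z)$ be the class of the pushforward of $\theta$. By (6.4),
$$\langle x_{ij},z\rangle=\langle b_{ij},f\rangle.\tag{6.6}$$

The cochain $\delta a\cup\epsilon_i$ is finitely supported on the cover $\tilde X/C'\supset\bar P$ of $X'$. Its coboundary can be computed inside $\bar P$, because $P$ contains every square with an edge in the support of $\delta a$. Pushing forward and using (5.1) and (6.2), we obtain
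$$\sum_jx_{ij}=\sum_jx_{0j}.\tag{6.7}$$

Similarly, each component of $\bar Q_\nu$ lies in the cover of $X'$ with the same fundamental group. The cochain $\mathbf 1_{\{F_\nu=h+1\}}\cup\delta b$ is finitely supported on the union of these covers. Its coboundary can be computed inside $\bar Q_\nu$, because $Q$ is the carrier of $\mathfrak q$. By (5.1) and (6.5), all junctions of a necklace define the same class:
$$x_{ij}=x_{i,j+s_i}.\tag{6.8}$$

For $1\le i\le k$, put
$$y_i=\sum_{j=0}^{s_i-1}x_{ij}-s_i\,x_{00}.$$
Equations (6.7) and (6.8) give
$$n_iy_i=\sum_jx_{ij}-\sum_jx_{0j}=0.$$
Equations (6.3) and (6.6) give $\langle y_i,z\rangle=\mu_i$.

Therefore $\mu_i\mapsto y_i$ defines a homomorphism $M\to H^2(X';\mathbb Z)$, and evaluation on $z$ is a left inverse. So $M$ is a direct summand of the torsion subgroup of $H^2(X';\mathbb Z)$. By universal coefficients, that subgroup is isomorphic to the torsion subgroup of $H_1(G';\mathbb Z)$, which is itself a direct summand of $H_1(G';\mathbb Z)$. ∎

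## 7. Proofs of Theorem A and Corollary C

*Proof of Theorem A.* Let $\Gamma$ be a virtually special hyperbolic group.

Suppose first that $\Gamma_0\in\mathcal E$ has index $j$ in $\Gamma$. For any finite-index $\Gamma'\le\Gamma$, the torsion in $H_1(\Gamma'\cap\Gamma_0;\mathbb Z)$ is killed by $2$. By transfer, the torsion in $H_1(\Gamma';\mathbb Z)$ is killed by $2\cdot j!$. So $\Gamma$ does not have all virtual torsion.

Now suppose that no finite-index subgroup lies in $\mathcal E$. Passing to finite index, we may assume that $\Gamma=\pi_1X_0$ with $X_0$ compact and special. By Lemma 2.1(1), we may also assume that distinct translates of any hyperplane of $\tilde X_0$ have trivially intersecting stabilizers.

Among the connected locally convex subcomplexes of $X_0$ with fundamental group outside $\mathcal E$, choose a minimal one, $X_1$. Removing the open carrier of any hyperplane of $X_1$ leaves smaller locally convex subcomplexes. So each hyperplane gives a malnormal splitting of $\pi_1X_1$ with vertex groups in $\mathcal E$. In particular, the hyperplane groups of $X_1$ lie in $\mathcal E$.

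By the theorems of Grushko and Stallings, $\pi_1X_1$ has a one-ended free factor $G$ that is not a surface group. It is quasiconvex, so it acts cocompactly on a convex subcomplex $\tilde X\subset\tilde X_1$. The quotient $X$ is special, because it maps to $X_1$ by a local isometry.

Restrict one of the above splittings to a $G$-cocompact subtree. By (F3) and (F7), this is a malnormal splitting of $G$ with vertex groups in $\mathcal E$. For the same reason, the hyperplane stabilizers of $\tilde X$ lie in $\mathcal E$. Thus (H) holds.

By Proposition 6.1, any finite abelian group $M$ is a direct summand of $H_1(G';\mathbb Z)$ for some finite-index $G'\le G$. The group $G'$ is quasiconvex in $\Gamma$, so by (F1) it is a retract of a finite-index $\Gamma'\le\Gamma$. Hence $M$ is a direct summand of $H_1(\Gamma';\mathbb Z)$. ∎

*Proof of Corollary C.* In both cases $G$ is residually finite. It embeds in $\widehat A$, so it is torsion-free by (F4).

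Suppose that $G$ is residually free. Its finitely presented subgroups are separable [BW], so a subgroup $\mathbb Z^2$ would have closure $\widehat{\mathbb Z}^2$. But $\widehat A$ contains no such subgroup [WZ, Theorem D]. A finitely generated residually free group without $\mathbb Z^2$ subgroups is a limit group [Ba], is hyperbolic [Se], and is virtually special [W2]. So it suffices to treat the first case.

The profinite completion determines the abelianizations of the finite-index subgroups. Those of $G$ therefore have no 3-torsion. By Theorem A, $G$ is virtually in $\mathcal E$.

By the Kurosh theorem, each one-ended factor in the Grushko decomposition of $G$ is then virtually a surface group. By (F5) it is a surface group, so $G\in\mathcal E$. Finally, groups in $\mathcal E$ are distinguished from one another by their profinite completions [AF1, Theorem 6.1]. ∎
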